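# Ground states and positive-energy representations throughout two-dimensional topological phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the gapped phase of a two-dimensional commuting Hamiltonian with local topological order, such as any Kitaev quantum double model or Levin–Wen model. We prove that, for every Hamiltonian in the interior of this phase, the irreducible positive-energy representations are exactly the anyon sectors, and that there are finitely many. The infinite-volume ground states are exactly the mixtures of lowest-energy states of these sectors. For a generic translation-invariant Hamiltonian in the phase, the infinite-volume ground state is unique.

## 1. Introduction

Cha, Naaijkens and Nachtergaele [1] determined all infinite-volume ground states of Kitaev's quantum double model for abelian groups. They asked whether this can be done for non-abelian groups. They also predicted that the charged ground states do not survive a generic perturbation, although the anyon structure should.

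The best previous results that we know are the following.

- **Ground states.** Hamdan [2] studied ground states of the non-abelian model associated with irreducible representations of the quantum double. We know of no completeness theorem for a non-abelian model, or for general weak perturbations of the toric code.
- **Anyon sectors.** Representations satisfying the cone superselection criterion were classified for quantum double models [3], for Levin–Wen models [4], and under the entanglement bootstrap axioms [5]. Their structure is invariant within a phase, under suitable hypotheses [6, 7]. In these works the criterion is a postulate, so they do not exclude other ground states or other positive-energy representations.
- **Perturbations.** The gap above the vacuum survives weak perturbations [8, 9]. Uniqueness of the ground state is known for weak perturbations of non-interacting systems [10], and local stability is known for invertible frustration-free states [11]. The last two settings have no anyons.

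We answer the question and prove the prediction of [1]. The classification holds throughout the interior of the phase, with no smallness, commutativity or frustration-freeness assumption on the Hamiltonian. It also derives the cone criterion from positivity of the energy, a lattice counterpart of the Buchholz–Fredenhagen theorem [12].

The main tool is a surgery that glues an arbitrary state to the vacuum along a square. Its cost is a constant plus a multiple of the number of excitations near the cut, whatever the length of the cut. Using it on both sides of the cut shows that a state of bounded energy has boundedly many excitations in the whole plane.

## 2. Setting and results

### Interactions

Place $\mathbb C^d$, $d\ge2$, at each site of $\mathbb Z^2$. Let $\mathcal A$ be the quasi-local algebra and $\mathcal A_X$ the subalgebra of a region $X$. Distances use the maximum norm, and connectedness refers to nearest neighbours. Write $X^{+r}$ for the $r$-neighbourhood of $X$, $B(x,r)=\{x\}^{+r}$ and $B_L=B(0,L)$.

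Let $\mathbb E_X$ be the trace-preserving conditional expectation onto $\mathcal A_X$. For finite $J$ and $A\geq 0$, summing over the Weyl unitaries $u\in\mathcal A_J$ gives
$$A\le \sum_u u^*Au=d^{2|J|}\,\mathbb E_{J^c}(A).\tag{1}$$

Put $\|a\|_{x,k}=\|a\|+\sup_r(1+r)^k\|a-\mathbb E_{B(x,r)}a\|$, and call $a$ *almost local* if all these norms are finite. An *interaction* is a family $H=(h_x)$ of self-adjoint elements with $\|H\|_k:=\sup_x\|h_x\|_{x,k}<\infty$ for all $k$. Interactions form a Fréchet space $\mathcal I$. The derivation $\delta_H=\sum_x[h_x,\cdot\,]$ generates the dynamics $\tau^H_t=e^{it\delta_H}$, and local elements form a core.

A state $\omega$ is a *ground state* if $\omega(A^*\delta_H(A))\ge0$ for all local $A$. It has *gap* $\gamma>0$ if the left side is at least $\gamma(\omega(A^*A)-|\omega(A)|^2)$. A representation has *positive energy* if $\tau^H_t$ is implemented in it by $e^{it\hat H}$ with $\hat H$ bounded below.

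A *gapped path* $(H_s,\nu_s)$ consists of termwise $C^1$ interactions, with $H_s$ and $\dot H_s$ bounded in $\mathcal I$, and ground states $\nu_s$ with a common gap. We also require that $s\mapsto\nu_s(a)$ is differentiable for almost local $a$, with $|\dot\nu_s(a)|\le C\|a\|_{0,k}$ for some $C,k$.

We use the following known facts. In (Q1), $k'$ depends only on $k$.

**(Q1)** [13, §2]. One has $\|\delta_K(a)\|_{x,k}\le C_k\|K\|_{k'}\|a\|_{x,k'}$. A bounded, termwise continuous family $K_s\in\mathcal I$ generates automorphisms with $\alpha_0=\mathrm{id}$ and $\dot\alpha_s=\alpha_s\circ i\delta_{K_s}$. They satisfy $\|\alpha_s^{\pm1}(a)\|_{x,k}\le p_k(|s|)\|a\|_{x,k}$, where the polynomial $p_k$ depends only on a bound for $\sup_s\|K_s\|_{k'}$.

Products of such automorphisms and their inverses are called *locally generated*. They act termwise on $\mathcal I$, by homeomorphisms.

**(Q2)** For each $\gamma>0$ there is a real function $g$, with all absolute moments finite, such that the *spectral flow* $\alpha_s$ generated by
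$$K_s=\Big(\int g(t)\,\tau_t^{H_s}(\dot h_{x,s})\,dt\Big)_x$$
satisfies $\nu_s=\nu_0\circ\alpha_s$ in each of these cases:

- (a) $(H_s,\nu_s)$ is a gapped path with gap $\gamma$ [13, Theorem 3.2].
- (b) $H_s=H+sV$, where $V$ has finitely many nonzero terms, $\hat H$ implements $\tau^H$ in some representation, and $\nu_s$ is given by the lowest eigenvector of $\hat H+s\sum_x v_x$, whose eigenvalue is simple and isolated by at least $\gamma$ [14, §2].

### Reference models

Fix $N=(n_x)$, where the $n_x\in\mathcal A_{B(x,1)}$ are self-adjoint, commute, are uniformly bounded, and have spectrum in $\{0,1,2,\dots\}$. Put $N_Y=\sum_{y\in Y}n_y$. For finite $Y$, let $P_Y$ be the projection onto $\ker N_Y$. We assume throughout that $P_Y\ne0$ and that, for some integer $\ell\ge1$:

**(TO)** If $Y$ is finite, $\mathbb Z^2\setminus Y$ is connected and $X^{+\ell}\subset Y$, then $P_Y\mathcal A_XP_Y=\mathbb CP_Y$.

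This is local topological order [8], imposed on all regions without holes, in the spirit of [15]. Section 9 verifies it for all quantum double and Levin–Wen models.

By compactness there is a state $\omega_0$ with $\omega_0(n_x)=0$ for all $x$. In the situation of (TO), $P_YAP_Y=\omega_0(A)P_Y$. Hence for every state $\varphi$,
$$\varphi(P_Y)=1\quad\Longrightarrow\quad\varphi=\omega_0\text{ on }\mathcal A_X.\tag{2}$$
So $\omega_0$ is the only state annihilating all $n_x$, and it is pure. Let $(\pi_0,\mathcal H_0,\Omega)$ be its GNS triple. We usually suppress representation symbols.

In any representation, and for finite $D$, let $q_D$ be the projection onto $\bigcap_{y\notin D}\ker n_y$. Call the representation *finitely excited* if $q_D\uparrow1$ as $D\uparrow\mathbb Z^2$. Since $1-q_D\le N_{D^c}$, this is equivalent to density of the form domain
$$\mathcal Q=\Big\{\psi:\ \langle\psi,N\psi\rangle:=\sum_y\langle\psi,n_y\psi\rangle<\infty\Big\}.$$

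An *anyon sector* of a pure state is a class of irreducible representations that are unitarily equivalent to its GNS representation on $\mathcal A_\Lambda$, for every cone $\Lambda$ with opening angle in $(0,2\pi)$. This is the definition used in [3, 4].

### Results

**Theorem 1 (finitely many sectors).** There are at most $d^{800\ell^2}$ classes of irreducible finitely excited representations. Let $(\pi_a,\mathcal H_a)$ be representatives, including $\pi_0$. Every finitely excited representation is a direct sum of copies of the $\pi_a$. For locally generated $\alpha$, the anyon sectors of $\omega_0\circ\alpha$ are exactly the classes of the $\pi_a\circ\alpha$.

Say that $(H,\omega)$ *lies in the phase of $N$* if $\omega$ is a gapped ground state of $H\in\mathcal I$ and $\omega=\omega_0\circ\alpha$ with $\alpha$ locally generated. By (Q2), this includes every pair joined to $(N,\omega_0)$ by gapped paths.

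Call the pair *stable* if, for each $V\in\mathcal I$, there is a gapped path $(H+sV,\nu_s)_{0\le s\le\varepsilon}$ with $\varepsilon>0$ and $\nu_0=\omega$. The stable pairs are what we mean by the interior of the phase.

**Theorem 2 (main theorem).** Let $(H,\omega_0\circ\alpha)$ be a stable pair in the phase of $N$.

1. A representation has positive energy for $H$ if and only if it is a direct sum of copies of the $\pi_a\circ\alpha$.
2. Let $\hat H_a$ implement $\tau^H$ in $\pi_a\circ\alpha$, and put $\mathcal G_a=\ker(\hat H_a-\inf\operatorname{spec}\hat H_a)$, which may be zero. Then $\mathcal G_0=\mathbb C\Omega$. The ground states of $H$ are exactly the states
$$A\mapsto\sum_a\operatorname{Tr}\big(\rho_a\,\pi_a(\alpha(A))\big),$$
where $\rho_a\ge0$ is supported on $\mathcal G_a$ and $\sum_a\operatorname{Tr}\rho_a=1$.

**Theorem 3 (criterion for stability).** A pair $(H,\omega_0\circ\alpha)$ in the phase of $N$ is stable if and only if $\omega_0$ is a ground state of $\alpha(H)-cN$ for some $c>0$. The interactions that belong to stable pairs form an open subset of $\mathcal I$ containing $N$.

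In particular, Theorem 2 applies to every sufficiently weak perturbation of $N$, with no further hypothesis.

Let $T_x$ denote the translations. When $n_x=T_x(n_0)$, let $\mathcal O$ be the set of translation-invariant $H$ that belong to a stable pair $(H,\omega_0\circ\alpha)$ with $\alpha$ commuting with translations.

**Theorem 4 (generic uniqueness).** The set $\mathcal O$ is an open neighbourhood of $N$ in the space of translation-invariant interactions. The interactions with exactly one ground state form a dense $G_\delta$ subset of $\mathcal O$.

Uniqueness here is among all ground states, translation invariant or not.

**Corollary 5.** Theorems 1–4 apply to the quantum double model of every finite group $G$ and to the Levin–Wen model of every unitary fusion category $\mathcal C$. The labels $a$ are the irreducible representations of $D(G)$, respectively the simple objects of the centre $Z(\mathcal C)$.

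For the unperturbed models, every $\mathcal G_a$ is nonzero and consists of the vectors that violate the least number $m_a$ of constraints. For the representation of $D(G)$ given by a conjugacy class $C$ and an irreducible representation $R$ of its centralizer,
$$m_{(C,R)}=\mathbf 1[C\ne\{e\}]+\mathbf 1[R\text{ is nontrivial}].$$

Stability cannot be dropped from Theorem 2. The all-up state of the Ising ferromagnet is a gapped ground state in the trivial phase, which has only one sector, but there are other ground states. Our results do not cover phases without a commuting representative, such as chiral phases. Theorem 4 does not decide uniqueness for a prescribed perturbation.

## 3. A normal form

A *normal form* of $H$ is an expansion $\delta_H=\sum_{x}\sum_{r\ge0}[w_{x,r},\cdot\,]$ with
$$w_{x,r}=w_{x,r}^*\in\mathcal A_{B(x,r+1)},\qquad w_{x,r}P_{B(x,r)}=0,$$
and with $\sup_x\|w_{x,r}\|$ decaying faster than every power of $r$. Its terms satisfy
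$$\pm w_{x,r}\le\|w_{x,r}\|\,N_{B(x,r)}.\tag{3}$$
The next lemma combines ideas of Kitaev [16, Appendix D] and Bravyi, Hastings and Michalakis [8].

**Lemma 6.** If $\omega_0\circ\delta_H=0$, then $H$ has a normal form with $\|w_{x,r}\|\le C_k\|H\|_{k+3}(1+r)^{-k}$. Consequently, for local $A$,
$$|\omega_0(A^*\delta_H(A))|\le C\|H\|_7\;\omega_0(A^*\delta_N(A)).\tag{4}$$

*Proof.* The dynamics $\sigma_t=\tau^N_t$ is $2\pi$-periodic, preserves $\omega_0$, and enlarges supports by at most $2$. Put
$$\bar h_x=\frac1{2\pi}\int_0^{2\pi}\sigma_t(h_x)\,dt,\qquad s_x=\frac1{2\pi}\int_0^{2\pi}t\,\sigma_t(h_x)\,dt.$$
Integration by parts gives $h_x=\bar h_x+i\sum_y[n_y,s_x]$. Approximating $s_x$ by its conditional expectations on balls gives
$$\|[n_y,s_x]\|_{y,k}\le C_k\|H\|_{k+3}(1+|x-y|)^{-3}.$$
We may therefore regroup the double sum. With $S=(s_x)$, we get $\delta_H=\sum_y[u_y,\cdot\,]$, where
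$$u_y=\bar h_y-\omega_0(h_y)-i\delta_S(n_y),\qquad\|u_y\|_{y,k}\le C_k\|H\|_{k+3}.$$

We claim that $u_y\Omega=0$. In $\mathcal H_0$, the operator $N$ has integer spectrum and kernel $\mathbb C\Omega$, so $\bar h_y\Omega=\omega_0(h_y)\Omega$. Also $\omega_0\circ\delta_S=0$, since $\omega_0\circ\delta_H=0$ and $\omega_0$ is $\sigma$-invariant. Thus for all local $A$,
$$\omega_0(A\,\delta_S(n_y))=-\omega_0(\delta_S(A)\,n_y)=0,$$
which proves the claim.

Fix $x$, and write $u=u_x$ and $P_r=P_{B(x,r)}$. For $r\ge\ell$ and $u'=\mathbb E_{B(x,r-\ell)}u$, (TO) gives
$$\|u'P_r\|=\|u'\Omega\|\le\|u-u'\|.$$
Hence $\|uP_r\|\le2\|u-u'\|$. It follows that $u^{(r)}=(1-P_r)\,\mathbb E_{B(x,r)}(u)\,(1-P_r)$ satisfies
$$\|u-u^{(r)}\|\le C_k\|u\|_{x,k}(1+r)^{-k}.$$
Take $w_{x,r}=u^{(r)}-u^{(r-1)}$, with $u^{(-1)}=0$.

Finally, $\omega_0(A^*\delta_H(A))=\sum_{x,r}\omega_0(A^*w_{x,r}A)$ and $\omega_0(A^*\delta_N(A))=\langle A\Omega,NA\Omega\rangle$. So (3) with $k=4$ gives (4). ∎

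## 4. Surgery

For $L\ge\ell+4$ put
$$\Gamma=\{y:|y|\in\{L,L+1\}\},\qquad R=\Gamma^{+(\ell+1)},\qquad p=(L,0),\qquad r_0=3\ell+5.$$
If $y\notin\Gamma$, then $n_y$ is supported either in $B_L$ or in its complement.

**Lemma 7.** Let $X$ be $B_L$ or its complement. There is a unital completely positive map $\Phi$ on $\mathcal A$ such that, for every state $\varphi$, the state $\varphi'=\varphi\circ\Phi$ has the following properties.

- (a) $\varphi'=\omega_0$ on $\mathcal A_{X\setminus R^{+1}}$, and $\varphi'=\varphi$ on $\mathcal A_{X^c\setminus R^{+1}}$.
- (b) $\varphi'(n_y)=0$ for $y\in X\setminus\Gamma$, and $\varphi'(n_y)=\varphi(n_y)$ for $y\in X^c\setminus\Gamma$.
- (c) $\varphi'(N_\Gamma)\le C(1+\varphi(N_R))$, with $C$ independent of $L$ and $\varphi$.
- (d) If $\varphi(N_R)=0$, then $\varphi'(n_y)=0$ for $y\in\Gamma\setminus B(p,r_0)$.

If $X=B_L$, then $\Phi(A)=\sum_iA_i^*AA_i$ for finitely many local $A_i$.

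*Proof.* For $Z\subset R$, let $\Pi_Z=P_{R\setminus Z}\prod_{y\in Z}(1-P_{\{y\}})$. These projections sum to $1$ and record which sites of $R$ are excited. We will construct unital completely positive maps $\Theta_Z$ on $\mathcal A_X$ and set
$$\Phi(A)=\sum_Z\Pi_Z\,(\Theta_Z\otimes\mathrm{id}_{X^c})(A)\,\Pi_Z.$$
For $X=B_L$ this map acts on finitely many sites, which gives the last assertion.

*Cutting the ring.* Fix $Z$, put $Z'=Z\cup\{p\}$, and define
$$Y=R\setminus (Z')^{+(2\ell+4)},\qquad S=\Gamma\setminus (Z')^{+r_0}.$$
Each ball of radius $2\ell+4$ centred in $R$ meets both components of $R^c$. Since $Z'\ne\emptyset$, the complement of $Y$ is connected. Also $S^{+(\ell+1)}\subset Y$.

If $\varphi(\Pi_Z)>0$, the conditioned state $\varphi_Z=\varphi(\Pi_Z\cdot\Pi_Z)/\varphi(\Pi_Z)$ satisfies $\varphi_Z(P_Y)=1$. By (2),
$$\varphi_Z=\omega_0\quad\text{on }\mathcal A_{S^{+1}}.\tag{5}$$

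*Gluing.* We use the interaction algebras of Bravyi and Vyalyi [17]. Let $\mathcal M\subset\mathcal A_{X\cap S^{+1}}$ be the unital $*$-algebra generated by the slices $(\mathrm{id}_X\otimes\xi)(n_y)$, where $y\in S$ and $\xi$ is a bounded functional on $\mathcal A_{X^c}$. Put $\mathcal B=\mathcal M'\cap\mathcal A_X$. Then
$$n_y\in\mathcal M\otimes\mathcal A_{X^c}\quad(y\in S),\qquad n_y\in\mathcal B\quad(y\in X\setminus\Gamma),\qquad\mathcal A_{X\setminus R^{+1}}\subset\mathcal B.$$
The second statement holds because an element of $\mathcal A_X$ that commutes with an operator also commutes with its slices.

Let $z_j$ be the minimal central projections of $\mathcal M$. Since $z_j\mathcal M$ is a full matrix algebra, $z_j\mathcal A_Xz_j\cong z_j\mathcal M\otimes z_j\mathcal B$. Let $\eta_j$ be the state $\omega_0/\omega_0(z_j)$ on $z_j\mathcal B$, or any state if $\omega_0(z_j)=0$. Define
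$$\Theta_Z(A)=\sum_j(\mathrm{id}\otimes\eta_j)(z_jAz_j)\in\mathcal M.$$
This map is the identity on $\mathcal M$. Let $\varphi_Z'=\varphi_Z\circ(\Theta_Z\otimes\mathrm{id})$.

By (5), $\varphi_Z(z_j)=\omega_0(z_j)$. So for $B\in\mathcal B$,
$$\varphi'_Z(B)=\sum_j\eta_j(z_jB)\,\omega_0(z_j)=\omega_0(B).$$
Moreover $\varphi'_Z=\varphi_Z$ on $\mathcal M\otimes\mathcal A_{X^c}$. In particular $\varphi'_Z(n_y)=0$ for $y\in S$.

Now $\varphi'=\sum_Z\varphi(\Pi_Z)\varphi'_Z$. Statements (a) and (b) follow, because $\Pi_Z$ commutes with every $n_y$ and with $\mathcal A_{X^c\setminus R^{+1}}$. Statement (c) follows from
$$|\Gamma\setminus S|\le(2r_0+1)^2(1+|Z|),\qquad\sum_Z|Z|\,\Pi_Z\le N_R.$$
In (d), only $Z=\emptyset$ occurs. ∎

## 5. Proof of Theorem 1

The next lemma adapts the cleaning method of Bravyi, Poulin and Terhal [18].

**Lemma 8.** Let $D=B(x,r)$ and let $\pi$ be any representation. If $e_1,\dots,e_M\le q_D$ are nonzero, mutually orthogonal projections in $\pi(\mathcal A)''$, then $M\le d^{2\kappa}$, where
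$$\kappa=(2r+2\ell+1)^2+(\ell+1)(2\ell+1).$$

*Proof.* Choose coordinates with $x=0$. Let $\varphi_i$ be the state of a unit vector in the range of $e_i$, and let $\epsilon>0$. By Kaplansky's theorem, approximate $\sum_i i\,e_i$ strongly by local self-adjoint elements. Their spectral projections give mutually orthogonal projections $F_i\in\mathcal A_{B_L}$ with $\varphi_i(F_i)\ge1-\epsilon$. We may take $L>r+2\ell$.

Let $D_\pm=D\cup\{(\pm t,0):t\ge0\}$, and put
$$X_+=B_{L-\ell}\setminus D_+^{+\ell},\qquad X_-=B_{L+1}\setminus D_-^{+\ell},\qquad J=B_{L+1}\setminus(X_+\cup X_-).$$
The set $J$ consists of $D^{+\ell}$ and an $(\ell+1)\times(2\ell+1)$ rectangle, so $|J|\le\kappa$.

The sets $Y_+=B_L\setminus D_+$ and $Y_-=B_{L+1+\ell}\setminus D_-$ have connected complements and contain $X_+^{+\ell}$ and $X_-^{+\ell}$, respectively. Also $\varphi_i(P_{Y_\pm})=1$.

For $(X_+,Y_+)$, (TO) is the Knill–Laflamme condition [19]. So a single channel recovers every density matrix on $B_{L+1}$ supported in $P_{Y_+}$ from its marginal on $B_{L+1}\setminus X_+$. Its adjoint maps the $F_i$ to operators $F_i'\ge0$ on $B_{L+1}\setminus X_+$, with $\sum_iF'_i\le1$ and $\varphi_i(F'_i)\ge1-\epsilon$.

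Now $\mathbb E_{J^c}(F'_i)\in\mathcal A_{X_-}$, where every $\varphi_i$ equals $\omega_0$ by (2). By (1),
$$M(1-\epsilon)\le d^{2|J|}\sum_i\omega_0(\mathbb E_{J^c}F_i')\le d^{2\kappa}.\qquad∎$$

**Decomposition.** By Lemma 8, for each ball $D$, the projection $q_D$ is a finite sum of minimal projections of $\pi(\mathcal A)''$. A nonzero vector in the range of a minimal projection generates an irreducible subrepresentation. So if $q_D\uparrow1$, then $\pi$ is a direct sum of irreducible representations, each finitely excited.

**Counting.** Take $M$ inequivalent irreducible finitely excited representations. Choose a finite $D$ with $q_D\ne0$ in each, and in each choose a unit vector in the range of $q_D$. Apply Lemma 7 with $X=B_L$, where $D\subset B_L\setminus R$.

The new states are normal in the respective representations. By (b) and (d), they have no excitations outside $D'=B(p,r_0)$. Thus $q_{D'}\ne0$ in all $M$ representations. Apply Lemma 8 to their direct sum, with $r=r_0$. Since $2\kappa\le800\ell^2$, we get $M\le d^{800\ell^2}$.

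**Finitely excited implies the cone criterion.** We use the following standard fact [20, Corollary 2.6.11]. Two factor states of $\mathcal A_\Lambda$ are quasi-equivalent if and only if the norm of their difference on $\mathcal A_{\Lambda\setminus B_t}$ tends to zero as $t\to\infty$. The restriction of an irreducible representation of $\mathcal A$ to $\mathcal A_\Lambda$ is a factor representation, since its centre commutes with all of $\mathcal A$.

Let $\varphi$ be a vector state from $q_D\mathcal H_a$, with $D$ a ball about $0$, and let $\Lambda$ be a cone. Choose a lattice path $\lambda$ from $0$ to infinity that stays within bounded distance of the half-line opposite to the axis of $\Lambda$. Put $Z=(D\cup\lambda)^{+\ell}$. Applying (2) to the sets $B_L\setminus(D\cup\lambda)$ gives $\varphi=\omega_0$ on $\mathcal A_{Z^c}$.

For $A\in\mathcal A_{\Lambda\setminus B_t}$, with $u$ ranging over the unitaries at site $y$, (Q1) gives
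$$\|\alpha(A)-\mathbb E_{Z^c}\alpha(A)\|\le\sum_{y\in Z}\sup_u\|[A,\alpha^{-1}(u)]\|\le C\|A\|\sum_{y\in Z}\big(1+\operatorname{dist}(y,\Lambda\setminus B_t)\big)^{-2}.$$
Along $Z$ the distance to $\Lambda$ grows linearly, so the last sum tends to zero by dominated convergence. Hence $\pi_a\circ\alpha$ and $\pi_0\circ\alpha$ are quasi-equivalent on $\mathcal A_\Lambda$.

Quasi-equivalent factor representations on separable spaces are unitarily equivalent if both commutants are infinite. Suppose that the commutant of $\pi_a(\alpha(\mathcal A_\Lambda))$ were finite for some $a$, possibly $a=0$. Then $\pi_a(\alpha(\mathcal A_{\Lambda^c}))''$ would have a normal tracial state. So $\varphi\circ\alpha$ would be quasi-equivalent to the trace on $\mathcal A_{\Lambda^c}$.

By (TO), every ball of radius $\ell$ contains a site with $n_x\ne0$. Let such sites tend to infinity along the axis of $\Lambda^c$. For each $t$, the distance from $\alpha^{-1}(n_x)$ to $\mathcal A_{\Lambda^c\setminus B_t}$ tends to zero. These elements have normalized trace at least $d^{-9}$, but their expectation in $\varphi\circ\alpha$ is eventually zero. This contradicts the quasi-equivalence criterion.

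**The cone criterion implies finitely excited.** Suppose that $\pi\circ\alpha$ satisfies the criterion. Let $I$ be a closed quadrant and $\Lambda$ a wider cone with the same apex and axis. The positive elements $f_x=\mathbb E_\Lambda(\alpha^{-1}(n_x))$ satisfy
$$\sum_{x\in I}\|f_x-\alpha^{-1}(n_x)\|<\infty.$$
So the form $\sum_{x\in I}f_x$ is densely defined in $\pi_0\circ\alpha$, and hence in $\pi\circ\alpha$. Therefore $N_I$ is densely defined in $\pi$, and the projections onto $\bigcap_{y\in I\setminus D}\ker n_y$ increase to $1$. Multiplying over the four quadrants gives $q_D\uparrow1$. ∎

## 6. Proof of Theorem 3

The notions in Theorems 2 and 3 are covariant under locally generated automorphisms. Replacing $H$ by $\alpha(H)$, we assume in this section and the next that $\alpha=\mathrm{id}$.

Call $H$ *$c$-coercive* if $\omega_0$ is a ground state of $H-cN$, that is,
$$\omega_0(A^*\delta_H(A))\ge c\,\langle A\Omega,NA\Omega\rangle\qquad(A\text{ local}).\tag{6}$$
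This implies that $\omega_0$ has gap $c$. Clearly $N$ is $1$-coercive.

**Stable implies coercive.** Take a gapped path $(H-sN,\nu_s)_{0\le s\le\varepsilon}$ starting at $\omega_0$. By (Q2a), $\nu_s=\omega_0\circ\alpha_s$.

The state $\omega_0$ is invariant under $\tau^{H-sN}$, because it annihilates the ranges of $\delta_H$ and $\delta_N$. Hence $\tau_t^{H-sN}(n_x)\Omega=0$. So every term of the generator $K_s$ annihilates $\Omega$, and $\omega_0\circ\delta_{K_s}=0$. Therefore
$$\frac{d}{ds}\,\omega_0(\alpha_s^{-1}(A))=-i\,\omega_0\big(\delta_{K_s}(\alpha_s^{-1}(A))\big)=0.$$
Thus $\nu_\varepsilon=\omega_0$, and $H$ is $\varepsilon$-coercive.

**Coercive implies stable, and openness.** We use the continuity argument of [8, 9]. Let $H$ be $c$-coercive, with GNS Hamiltonian $\hat H$ on $\mathcal H_0$. For $V\in\mathcal I$ and finite $F$, let $V^F$ keep only the terms $v_x$ with $x\in F$. Let $\alpha^F_s$ be the spectral flow of $H+sV^F$ with $\gamma=c/4$, and let $K^F_s$ be its generator.

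The interaction $W_s=\alpha_s^F(H+sV^F)-H$ has terms
$$s\,\alpha_s^F(v^F_x)+\int_0^s\alpha_u^F\big(i\delta_{K^F_u}(h_x)\big)\,du.$$
By (Q1), there are $k$ and $C$, independent of $F$ and $V$, such that $\|W_s\|_7\le C\|V\|_k$ whenever $\|V\|_k\le1$ and $0\le s\le1$. Take $\|V\|_k$ so small that the coefficient on the right of (4), applied to $W_s$, is at most $c/2$.

Let $\gamma(s)$ be the difference between the two lowest min–max values of $\hat H+s\sum_{x\in F}v_x$. It is continuous, and $\gamma(0)\ge c$.

Suppose that $\gamma(\cdot)\ge c/4$ on $[0,s]$. By (Q2b), $\omega_0\circ\alpha^F_s$ is the state of the lowest eigenvector. So $\omega_0$ is a ground state of $H+W_s$, which gives $\omega_0\circ\delta_{W_s}=0$. By (4) and (6), $H+W_s$ is $c/2$-coercive, and hence $\gamma(s)\ge c/2$. By continuity, these conclusions hold for all $s\in[0,1]$.

Now let $F\uparrow\mathbb Z^2$. Duhamel's formula and the uniform bounds in (Q1) show, in turn, that:

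- $\tau_t^{H+sV^F}\to\tau_t^{H+sV}$ pointwise;
- $K^F_s$ converges termwise;
- $\alpha^F_s$ converges pointwise to the spectral flow $\alpha_s$ of $H+sV$.

The interactions $H+W_s$ are bounded in $\mathcal I$ and converge termwise, so (6) passes to the limit. Thus $\alpha_s(H+sV)$ is $c/2$-coercive for $0\le s\le1$.

It follows that $(H+sV,\omega_0\circ\alpha_s)$ is a gapped path, the derivative bound coming from (Q1). Rescaling an arbitrary $V$ proves that coercivity implies stability. Taking $s=1$ then shows that every interaction near $H$ belongs to a stable pair. ∎

If $H$ and $V$ are translation invariant, then $\alpha_s$ commutes with translations. This proves the openness assertion of Theorem 4.

## 7. Proof of Theorem 2

By Theorem 3, $H$ is $c$-coercive. Fix any normal form $(w_{x,r})$ of $H$. Constants below may depend on it, but not on $L$ or on the state.

Call a term $w_{x,r}$

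- *inner* if $B(x,r+1)\subset B_L\setminus R^{+1}$;
- *outer* if $B(x,r+1)\subset B_L^c\setminus R^{+1}$;
- a *seam* term otherwise, in which case $B(x,r+1)$ meets $R^{+1}$.

Let $H_L$ be the sum of the inner terms. For any state $\varphi$, define the finite quantity
$$b_L(\varphi)=1+\sum_y\big(1+\big||y|-L\big|\big)^{-3}\varphi(n_y).$$

If $w_{x,r}$ is a seam term and $y\in B(x,r)$, then $2r\ge\big||y|-L\big|-\ell-5$. For given $y$ and $r$ there are at most $(2r+1)^2$ such $x$. So (3) and $\|w_{x,r}\|\le C(1+r)^{-6}$ give
$$\sum_{\rm seam}|\varphi(w_{x,r})|\le Cb_L(\varphi).$$
For either surgery, Lemma 7(b,c) gives $b_L(\varphi')\le Cb_L(\varphi)$. Hence
$$\sum_{\rm seam}\big(|\varphi(w_{x,r})|+|\varphi'(w_{x,r})|\big)\le Cb_L(\varphi).\tag{7}$$

**Step 1: a lower bound for every state.** Apply Lemma 7 with $X=B_L^c$. Then $\varphi'$ agrees with $\omega_0$ outside a finite set $J$. By (1),
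$$\varphi'\le\sum_u\omega_0(u^*\cdot u).$$
Since $\pi_0$ is irreducible, $\varphi'$ is given by a density matrix supported in $\mathcal A_J\Omega$. Applying (6) to its eigenvectors yields
$$\sum_{x,r}\varphi'(w_{x,r})\ge c\sum_y\varphi'(n_y)\ge c\,\varphi(N_{B_{L-1}}).$$
Outer terms vanish in $\varphi'$, and inner terms have the same expectation as in $\varphi$. By (7),
$$\varphi(H_L)\ge c\,\varphi(N_{B_{L-1}})-Cb_L(\varphi).\tag{8}$$

**Step 2: an upper bound from positivity of the energy.** Consider a positive-energy representation, normalized so that $\hat H\ge0$. Let $\psi$ be a unit vector in the domain of $\hat H$, with state $\varphi$ and energy $E=\langle\psi,\hat H\psi\rangle$. Local operators preserve this domain and satisfy $[\hat H,A]=\delta_H(A)$ on it.

Apply Lemma 7 with $X=B_L$. Since $\sum_iA_i^*A_i=1$,
$$\sum_{x,r}\big(\varphi'(w_{x,r})-\varphi(w_{x,r})\big)=\sum_i\varphi(A_i^*\delta_H(A_i))=\sum_i\langle A_i\psi,\hat HA_i\psi\rangle-E\ge-E.$$
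This time the outer terms cancel and the inner terms vanish in $\varphi'$. By (7),
$$\varphi(H_L)\le E+Cb_L(\varphi).\tag{9}$$

**Step 3: the number of excitations is bounded.** Put $f(M)=\varphi(N_{B_M})$. Combine (8) and (9), and average over $L=M+1,\dots,2M$. The average of $(1+||y|-L|)^{-3}$ is at most $C/M$ for every $y$. For $|y|>4M$ it is at most $8|y|^{-3}$, which is summable over the plane. Thus for $M\ge\ell+3$,
$$f(M)\le C(1+E)+\frac CM\,f(4M).\tag{10}$$

Inserting the trivial bound $f(4M)\le CM^2$ gives $f(M)\le C(1+E)M$. Inserting this into (10) once more gives $f(M)\le C(1+E)$. Therefore
$$\langle\psi,N\psi\rangle\le C\big(1+\langle\psi,\hat H\psi\rangle\big).$$
The domain of $\hat H$ is dense, so the representation is finitely excited. By Theorem 1, it is a direct sum of copies of the $\pi_a$.

**Step 4: the converse.** In a finitely excited representation, (3) shows that
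$$\mathfrak h(\chi,\psi)=\sum_{x,r}\langle\chi,w_{x,r}\psi\rangle\tag{11}$$
converges absolutely on $\mathcal Q$, and that $\mathfrak h\le CN$. For vector states from $\mathcal Q$, dominated convergence gives $b_L(\varphi)\to1$. So (8) yields $\mathfrak h\ge cN-C$. Hence $\mathfrak h$ is closed and bounded below, and it defines a self-adjoint operator $\hat H$ with form domain $\mathcal Q$.

A local $A$ commutes with all but finitely many $n_y$, so it preserves $\mathcal Q$. From (11),
$$\mathfrak h(\chi,A\psi)-\mathfrak h(A^*\chi,\psi)=\langle\chi,\delta_H(A)\psi\rangle.$$
Thus $A$ preserves the domain of $\hat H$, and $[\hat H,A]=\delta_H(A)$. This identity extends from the core of local elements to the domain of $\delta_H$. Differentiating $e^{-it\hat H}\tau_t^H(A)e^{it\hat H}$ weakly then shows that $\hat H$ implements $\tau^H$. This proves part 1.

**Step 5: ground states.** The GNS representation of a ground state has positive energy [20, Proposition 5.3.19]. By part 1, the state has the form $\sum_a\operatorname{Tr}(\rho_a\pi_a(\cdot))$.

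Ground states form a face [20, Theorem 5.3.37]. So each eigenvector $\psi$ of $\rho_a$ with nonzero eigenvalue defines a ground state. By irreducibility, its GNS Hamiltonian differs from $\hat H_a$ by a constant. Hence $\psi\in\mathcal G_a$.

Conversely, if $\psi\in\mathcal G_a$, then
$$\langle\psi,A^*\delta_H(A)\psi\rangle=\langle A\psi,(\hat H_a-\inf\operatorname{spec}\hat H_a)A\psi\rangle\ge0.$$
Finally, $\mathcal G_0=\mathbb C\Omega$ because $\omega_0$ is gapped. ∎

## 8. Proof of Theorem 4

Fix a local $A$ and $\eta>0$. The interactions that have two ground states differing by at least $\eta$ on $A$ form a closed set. This follows from weak$^*$ compactness and the continuity of $H\mapsto\delta_H(B)$ for local $B$. Taking countably many $A$ and $\eta$ shows that uniqueness is a $G_\delta$ condition.

For density, let $H\in\mathcal O$. We may again assume that $\alpha=\mathrm{id}$ and that $H$ is $c$-coercive.

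**Step 1: choosing the perturbation.** Let $w^1,w^2,\dots$ be a basis of the real vector space of local self-adjoint operators that annihilate $\Omega$. By (TO), there are $r_j$ with $w^j\in\mathcal A_{B_{r_j}}$ and $w^jP_{B_{r_j}}=0$. Consider
$$H(t)=H+\Big(\sum_jt_j\,T_x(w^j)\Big)_x,\qquad|t_j|\le\epsilon_j.$$
Choose $\epsilon_j>0$ so small that:

- all $H(t)$ lie in a prescribed neighbourhood of $H$;
- $\sum_j\epsilon_j\|w^j\|(1+r_j)^k<\infty$ for all $k$;
- $\sum_j\epsilon_j\|w^j\|(2r_j+1)^2\le c/2$.

Adding $t_jT_x(w^j)$ to $w_{x,r_j}$ gives a normal form of $H(t)$. By (3), $H(t)$ is $c/2$-coercive.

In each sector $a$, the form (11) is affine in $t$, and its domain does not depend on $t$. Its infimum $m_a(t)$ over unit vectors is therefore finite, concave and upper semicontinuous. Concave functions of one variable are differentiable almost everywhere. By Fubini's theorem for the product of uniform measures, there is a $t$, with all $|t_j|<\epsilon_j$, at which every partial derivative $\partial_jm_a$ exists.

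Fix this $t$. By Theorem 2, it suffices to show that $\mathcal G_a=0$ for $H(t)$ whenever $a\ne0$.

For a unit vector $\psi\in\mathcal G_a$, the energy of $\psi$ is an affine function of $t_j$ that touches $m_a$ from above. So
$$\sum_x\langle\psi,T_x(w^j)\psi\rangle=\partial_jm_a(t),$$
independently of $\psi$. By polarization and linearity, for every local $w$ with $w\Omega=w^*\Omega=0$ there is a number $\lambda(w)$ such that
$$\sum_x\langle\chi,T_x(w)\psi\rangle=\lambda(w)\langle\chi,\psi\rangle\qquad(\chi,\psi\in\mathcal G_a).\tag{12}$$

**Step 2: translations.** Translations permute the finitely many sectors. So they extend to normal automorphisms of $(\bigoplus_b\pi_b)(\mathcal A)''=\bigoplus_bB(\mathcal H_b)$.

The stabilizer $\mathbb L$ of $a$ has finite index in $\mathbb Z^2$. For $x\in\mathbb L$, $T_x$ is implemented on $\mathcal H_a$ by a unitary $U_x$. These unitaries form a projective representation, so $U_xU_y=\beta(x,y)U_yU_x$ for a bicharacter $\beta$.

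The operator $U_x\hat H_aU_x^*$ implements the same dynamics as $\hat H_a$ and has the same infimum. By irreducibility they are equal, so $U_x\mathcal G_a=\mathcal G_a$.

**Step 3: a hopping operator contradicts (12).** Suppose that $a\ne0$ and that $\psi\in\mathcal G_a$ is a unit vector. Choose a finite $D$ with $\xi=q_D\psi\ne0$. For $y\in\mathbb L$, put
$$F=|U_y\xi\rangle\langle\xi|\in B(\mathcal H_a),\qquad Q=1-P_{D\cup(D+y)}.$$
No nonzero vector of $\mathcal H_a$ is annihilated by all $n_x$. Hence $P_D\xi=0$ and $F=QFQ$.

By Kaplansky's theorem, $F$ is a strong limit in $\bigoplus_b\pi_b$ of a sequence of local contractions $A_i$. Equation (12) applies to $QA_iQ$. Its summands are bounded by $\|T_x(Q)\chi\|\,\|T_x(Q)\psi\|$, which is summable because $\chi,\psi\in\mathcal Q$.

By dominated convergence, (12) also holds for $F$. Only $x\in\mathbb L$ contribute, since otherwise $T_x(F)$ lies in another summand.

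Put $v(x)=|\langle U_x\xi,\psi\rangle|$. Since $v(x)\le\|(1-P_{D+x})\psi\|$, we have $v\in\ell^2(\mathbb L)$. Also $v(0)>0$. Apply (12) to $F$, first with $\chi=U_y\psi$ and then with $\chi=\psi$. This gives
$$\Big|\sum_{x\in\mathbb L}\beta(x,y)\,v(x)^2\Big|\le|\lambda(F)|\le\sum_{x\in\mathbb L}v(x+y)\,v(x).$$

The right side tends to zero as $|y|\to\infty$. Fix $0\ne y_0\in\mathbb L$. The dual group of $\mathbb L$ is compact, so there are integers $k_i\to\infty$ with $\beta(\cdot,y_0)^{k_i}\to1$ pointwise. Along $y=k_iy_0$, the left side tends to $\sum_xv(x)^2>0$. This is a contradiction. ∎

## 9. Proof of Corollary 5

The trivial group and the trivial category need no proof, so we exclude them.

For the quantum double model [21], on the square lattice or on its triangulation by parallel diagonals, assign each edge to its lower or left endpoint. Put $n_x=(1-A_x)+\sum_f(1-B_f)$, summed over the faces in the unit square with lower-left corner $x$.

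For the Levin–Wen model [22], use the conventions of [4]. Spins sit at vertices, and $B_f$ includes the requirement that labels match along the edges of $f$. Put $n_x=1-B_f$ for the same unit square.

In both cases $N$ is the usual Hamiltonian, which is commuting and frustration free.

### Verification of (TO), with $\ell=3$

Let $X,Y$ be as in (TO). Let $\Delta\subset\mathbb R^2$ be the union of the closed unit squares with all corners in $Y$. Its complement is connected. Hence each component of $\Delta$ is simply connected and has connected boundary, and each component of its interior is simply connected. The sites of $X^{+2}$ lie in the interior of $\Delta$.

Let $P\ge P_Y$ be the product of the constraints belonging to the faces of $\Delta$ and, in the quantum double case, to its vertices. We define *empty* product configurations $c$, all having the same restriction $c_0$ to $X^{+2}$, with two properties:

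1. The vectors $P|c\rangle$ with $c$ empty span the range of $P$.
2. If $c^\eta$ is obtained from an empty $c$ by replacing $c_0$ with a basis configuration $\eta$, then $P|c^\eta\rangle=\mu(\eta)P|c\rangle$, where $\mu(\eta)$ does not depend on $c$.

These properties imply (TO). Indeed, for $A\in\mathcal A_X$, the operator $\tilde A=P_{X^{+1}}AP_{X^{+1}}\in\mathcal A_{X^{+2}}$ commutes with every constraint. So for empty $c$,
$$PAP|c\rangle=P\tilde A|c\rangle=\Big(\sum_\eta\mu(\eta)\langle\eta|\tilde A|c_0\rangle\Big)P|c\rangle.$$
Thus $PAP\in\mathbb CP$, and hence $P_YAP_Y\in\mathbb CP_Y$.

*Quantum doubles.* Call $c$ empty if every edge of $\Delta$ carries the identity. A flat connection on a simply connected complex is gauge trivial, which gives property 1.

If $c^\eta$ is not flat on $\Delta$, then $\mu(\eta)=0$. Otherwise it is gauge trivial on $\Delta$. It still carries the identity on $\partial\Delta$, so the trivializing gauge transformation is constant on the boundary of each component. We may take it to be the identity there. It then leaves all edges outside $\Delta$ unchanged, so $\mu(\eta)=1$.

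*Levin–Wen models.* We use the standard skein description [23; 4, §4]. If labels fail to match along an edge of $\Delta$, then $P|c\rangle=0$. Otherwise $P|c\rangle$ depends only, and linearly, on the class of the string diagram $c$ in the skein module of a thin neighbourhood of $\Delta$. Here this neighbourhood is a disjoint union of disks.

Call $c$ empty if its labels match along the edges of $\Delta$, every edge of $\Delta$ not contained in $\partial\Delta$ carries the unit object, and every interior vertex carries the identity morphism.

The skein module of a disk is spanned by labellings of any planar tree joining its external legs. Taking a spanning tree of the boundary of each component of $\Delta$ gives property 1. In $c^\eta$, either some labels fail to match, or $\eta$ is a closed diagram in the interior of $\Delta$, disjoint from the strands of $c$. In the second case it evaluates to a scalar $\mu(\eta)$. This gives property 2.

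### Labels and ground spaces

By Theorem 1, the labels $a$ are the anyon sectors. These are the simple objects of $Z(\mathcal C)$ by [4]. For the quantum double model on the triangular lattice, they are the irreducible representations $(C,R)$ of $D(G)$ by [3].

For $H=N$ we may take $\hat H_a=N$. It has non-negative integer spectrum, so its infimum $m_a$ is an eigenvalue and $\mathcal G_a\ne0$.

To compute $m_{(C,R)}$, we use the classification of single-anyon states in [3]. For a vertex $v$ of a face $f$, the vectors of $\mathcal H_{(C,R)}$ that satisfy every constraint except possibly $A_v$ and $B_f$ form one copy of the $D(G)$-module $(C,R)$.

On this module, $B_f=1$ if $C=\{e\}$, and $B_f=0$ otherwise. As a representation of $G$, the module is induced from $R$. By Frobenius reciprocity, $A_v\ne0$ on it exactly when $R$ is trivial. So the minimum of $N$ on this module is the claimed value, which is at most $2$.

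A smaller $m_{(C,R)}$ would give a joint eigenvector of the constraints that violates at most one of them. Such a vector lies in one of these modules, a contradiction.

For the square lattice, put an ancilla in the state $|e\rangle$ on each diagonal, and multiply it by the holonomy along two sides of its square. This identifies the square model with the triangular model restricted to be flat on one triangle of each square, and it preserves $N$.

In a finitely excited representation of the triangular model, the vectors with only finitely many ancillas different from $|e\rangle$ are dense. So tensoring with the product representation of the ancillas gives a bijection of sectors. Taking $f$ above to be an unrestricted triangle shows that the numbers $m_a$ also agree. ∎
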